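\documentclass[12pt]{amsart}

\usepackage[leqno]{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\reach}{\rightsquigarrow}


\begin{document}

\title{Isovortical fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closures of generic coadjoint orbits of three-dimensional ideal hydrodynamics in the Sobolev norms $H^s$, $s<1$. If the vorticity of a smooth velocity field on a closed 3-manifold has finitely many zeros, then its orbit comes arbitrarily close, in $C^\theta$ for every $\theta<1$, to every smooth field with the same helicity.

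Such an orbit is therefore dense in its level set of helicity when $1/2\le s<1$, and dense among all velocity fields when $s<1/2$. This answers a question of Arnold and Khesin in these norms. An example shows that density fails at $s=1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Arnold1}, Arnold described the motion of an ideal fluid in terms of the group of volume preserving diffeomorphisms. The velocity field stays in one coadjoint orbit of this group, and fields in a common orbit are called {\sl isovortical}. In dimension three, {\sl helicity} is constant on orbits \cite{Moffatt, Arnold2}. Arnold and Khesin asked whether it is essentially the only invariant, and whether orbits fill out its level sets densely (see \S I.9 of \cite{AK}, and \cite{CCT}).

Both questions depend on a choice of topology. The first has a positive answer for invariants that are integrals of local densities \cite{Serre}, or that have sufficiently regular derivatives \cite{Kud, EPT}. The known answers to the second are negative. Khesin, Kuksin and Peralta-Salas \cite{KKP} used KAM tori to obstruct density in norms that control several derivatives of the vorticity, and Cardona, Chaidez and Torres de Lizaur \cite{CCT} obstructed it when one derivative is controlled. The energy bounds of Freedman and He \cite{FH} show that the linking of vortex tubes is detected already by the $L^2$ norm of the vorticity. As far as we know, there was no norm for which helicity is continuous and orbits were known to be dense in its level sets.

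In this paper we show that orbits are dense in level sets as soon as less than one derivative of the velocity is controlled. By Theorem~\ref{main}, if the vorticity of $u$ has finitely many zeros, then every smooth field with the helicity of $u$ is a limit of fields isovortical to $u$, in $C^\theta$ for all $\theta<1$. The hypothesis holds on an open and dense set of fields. We do not know whether it can be weakened to the requirement that the vorticity not vanish identically.

Corollary~\ref{sobolev} deduces that the $H^s$ closure of such an orbit is exactly its level set of helicity for $1/2\le s<1$. For $s<1/2$, and in particular in the energy norm, the orbit is dense among all velocity fields. Example~\ref{sharp} shows that the bound $s<1$ is optimal. By Corollary~\ref{casimir}, every invariant that is continuous in some $C^\theta$, $\theta<1$, is a function of helicity, with no assumption of differentiability. These results are kinematic and make no claim about solutions of the Euler equation.

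The starting point is a construction of Kazez and Roberts (\S4 of \cite{KR}). They shear a foliation along the levels of one coordinate, with infinite slope across one level. The result is isotopic to the original foliation, but its continuous tangent plane field is tangent to a {\sl phantom} surface that lies in no leaf. In \S\ref{Phantom} we shear the foliation by vortex lines in the same way, but steeply across every level. The velocity fields converge, and the vortex lines of the limit need not resemble those of the approximations. In \S\ref{Volume} and \S\ref{Plugs} this is used first to remove the volume constraint and then to reconnect vortex lines.

The remaining ingredients are known. The relation between helicity and the Calabi invariant appears in \cite{GG}, and plugs are used to study helicity in \cite{ES}. Lemma~\ref{corrugate} is an explicit instance of convex integration \cite{Gromov, McDuff}. Rapidly oscillating volume preserving diffeomorphisms are used for a different purpose in \cite{EPP}.

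\section{Definitions}

Throughout, $M$ is a closed, connected, oriented Riemannian 3-manifold with volume form $\mu_0$. Unless stated otherwise, forms and maps are smooth. Volume forms are positive.

\begin{definition}
A {\sl velocity field} is a coclosed 1-form, that is, the dual of a divergence free vector field. For any 1-form $u$, let $Pu$ be the unique velocity field that differs from $u$ by an exact form. The {\sl vorticity} of $u$ is $du$, and its {\sl vortex lines} are the integral curves of $\ker du$ on the set where $du\ne0$.

The {\sl orbit} $\mathcal O(u)$ consists of the fields $PG^*u$, where $G$ is a diffeomorphism that preserves $\mu_0$ and is isotopic to the identity.
\end{definition}

By Moser's theorem \cite{Moser}, such a $G$ is isotopic to the identity through volume preserving diffeomorphisms.

\begin{definition}
The {\sl helicity} of $u$ is $\Hel(u)=\int_M u\wedge du$.
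\end{definition}

Helicity is unchanged when a closed form is added to $u$, and when $u$ is pulled back by an orientation preserving diffeomorphism. It is continuous for the norm $\|Pu\|_{H^{1/2}}$. If $\sigma=\beta\,dy$ for functions $\beta$ and $y$, then $\sigma\wedge d\sigma=0$, and so
\begin{equation}\label{affine}
\Hel(u+r\sigma)=\Hel(u)+2r\int_M\sigma\wedge du \qquad (r\in\R).
\end{equation}

Fix $\theta\in(1/2,1)$, and set $|u|=\|Pu\|_{C^\theta}$. Since $C^\theta\subset H^{1/2}$, helicity is continuous for this seminorm. Since $P$ is bounded on $C^\theta$, we have $|u|\le C\|u\|_{C^\theta}$ and $|G^*u|\le C_G|u|$, where $C_G$ stays bounded as $G$ ranges over a $C^2$ bounded set of diffeomorphisms.

It is convenient to let the volume form vary.

\begin{definition}
Write $(u,\mu)\reach(u',\mu')$ if there are diffeomorphisms $G_k$, isotopic to the identity, with $G_k^*\mu=\mu'$ and $|G_k^*u-u'|\to0$. Write $u\reach u'$ for $(u,\mu_0)\reach(u',\mu_0)$.
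\end{definition}

Thus $u\reach u'$ means that $Pu'$ lies in the $C^\theta$ closure of $\mathcal O(u)$. Adding exact forms to $u$ and $u'$ does not affect these relations.

\begin{definition}
A {\sl box} $Q\subset M$ is a product of three bounded open intervals in positively oriented coordinates $(x,y,z)$ that extend to a neighborhood of $\overline Q$. It is a {\sl flow box} for $u$ if $du=dx\wedge dz$ near $\overline Q$.

A {\sl shear} is a diffeomorphism that has compact support in a box and preserves $z$. A {\sl slide} is a shear that also preserves $x$.
\end{definition}

Every point where $du\neq0$ lies in arbitrarily small flow boxes. In a flow box the vortex lines are parallel to the $y$-axis, and after adding an exact form to $u$ we always assume that $u=x\,dz$ there. This form is preserved by slides. By Cerf's theorem \cite{Cerf}, a diffeomorphism with compact support in a box is isotopic to the identity. The {\sl density} of a 3-form in a box is its ratio to $dx\wedge dy\wedge dz$.

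\section{Standard lemmas}

We collect three facts that will be used repeatedly.

\begin{lemma}\label{criterion}
If $w_k\to0$ uniformly and the forms $dw_k$ are uniformly bounded, then $|w_k|\to0$.
\end{lemma}

\begin{proof}
We have $\|Pw_k\|_{L^2}\le\|w_k\|_{L^2}\to0$. Choose $p>3/(1-\theta)$. The elliptic estimate $\|Pw\|_{W^{1,p}}\le C(\|dw\|_{L^p}+\|Pw\|_{L^2})$ shows that $Pw_k$ is bounded in $W^{1,p}$, which embeds compactly in $C^\theta$.
\end{proof}

\begin{lemma}\label{formal}
The relation $\reach$ has the following properties.
\begin{enumerate}
\item $(u,\mu)\reach(G^*u,G^*\mu)$ for every $G$ isotopic to the identity.
\item It is transitive.
\item Suppose $(u,\mu)\reach(u_k,\mu_k)$ for all $k$, that $|u_k-u'|\to0$, and that $\mu_k$ converges in $C^\infty$ to a volume form $\mu'$. Then $(u,\mu)\reach(u',\mu')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is immediate. The second follows by a diagonal argument, because each diffeomorphism acts continuously. In the third, $\mu_k$ and $\mu'$ have the same total volume. Moser's method \cite{Moser} gives diffeomorphisms $F_k$, converging to the identity in $C^\infty$, with $F_k^*\mu_k=\mu'$. Then $(u,\mu)\reach(F_k^*u_k,\mu')$ and $|F_k^*u_k-u'|\to0$, and a diagonal argument applies again.
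\end{proof}

Let $D$ be an open rectangle, and let $\mathcal G$ be the group of its compactly supported area preserving diffeomorphisms. By theorems of Smale \cite{Smale} and Moser, every $g\in\mathcal G$ is generated by a compactly supported time dependent Hamiltonian $H$. The integral of $H$ over space and time depends only on $g$ and defines the {\sl Calabi homomorphism} $\Cal:\mathcal G\to\R$.

\begin{prop}[Banyaga, \cite{Banyaga}]\label{banyaga}
The kernel of $\Cal$ is the commutator subgroup of $\mathcal G$.
\end{prop}

\section{Phantom vortex lines}\label{Phantom}

A shear may act on nearby levels of $z$ in very different ways. On a form $\psi\,dz$ this produces no large terms, and if the shear varies rapidly enough, only its average effect survives.

\begin{prop}\label{average}
Let $U$ be an open subset of a box $Q$, and suppose that $u=\psi\,dz$ on $U$. Let $\Phi_\xi$, $\xi\in\R^m$, be a smooth family of shears supported in a fixed compact subset of $U$, and let $\nu$ be a compactly supported probability measure on $\R^m$. For any volume form $\mu$, set
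$$\bar u=\int\Phi_\xi^*u\,d\nu(\xi),\qquad \bar\mu=\int\Phi_\xi^*\mu\,d\nu(\xi).$$
Then $(u,\mu)\reach(\bar u,\bar\mu)$.
\end{prop}

\begin{proof}
The measure $\nu$ is a weak limit of images of Lebesgue measure under smooth loops in a fixed ball, and the corresponding averages converge in $C^\infty$. By Lemma~\ref{formal}(3), we may therefore assume that the family is a smooth loop $\Phi_t$, $t\in\R/\mathbb Z$, and that $\nu=dt$. For small $h>0$ and $p=(x,y,z)\in Q$, let
$$G_h(p)=\Phi_{z/h}(p).$$
This map restricts to a diffeomorphism of each level of $z$, so it is a shear.

We first compute $G_h^*u$. Let $\tilde\psi(p,t)$ be $\psi(\Phi_t(p))$ minus its mean over $t$. This function has compact support in $U$, and
$$G_h^*u=\bar u+\tilde\psi(p,z/h)\,dz.$$
The exterior derivative of the last term involves only $\partial_x\tilde\psi$ and $\partial_y\tilde\psi$, so $dG_h^*u$ is bounded independently of $h$. The function $\eta(p,t)=\int_0^t\tilde\psi(p,\tau)\,d\tau$ is periodic in $t$, and the differential of $h\,\eta(p,z/h)$ is $\tilde\psi(p,z/h)\,dz+O(h)$. Hence
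\begin{equation}\label{close}
G_h^*u=\bar u+O(h)+\text{an exact form},
\end{equation}
where $O(h)$ refers to the uniform norm.

Next we correct the volume. Let $\rho(p,t)$ be the density of $\Phi_t^*\mu$, and let $\bar\rho(p)$ be its mean over $t$. The differential of $G_h$ is block triangular, so $G_h^*\mu$ has density $\rho(p,z/h)$. Set
$$e_h(x,y)=\int\big(\rho(x,y,z,z/h)-\bar\rho(x,y,z)\big)\,dz.$$
Integration by parts shows that $e_h$ and each of its derivatives is $O(h)$. Fix a function $\beta(z)$ with compact support and integral one. Let $\mu_h$ be the volume form that has density $\rho_h=\bar\rho+e_h\beta$ in $Q$ and equals $\mu$ elsewhere. Then $\mu_h\to\bar\mu$ in $C^\infty$.

Define $S_h(x,y,z)=(x,y,\zeta)$ by
$$\int_{z_0}^{\zeta}\rho(x,y,\tau,\tau/h)\,d\tau=\int_{z_0}^{z}\rho_h(x,y,\tau)\,d\tau,$$
where $z_0$ is the left endpoint of the range of $z$. The integrands are positive, agree near $\partial Q$, and have the same integral over the whole range. Thus $S_h$ is a diffeomorphism with compact support in $Q$, and $S_h^*G_h^*\mu=\mu_h$. The left side equals $\int_{z_0}^\zeta\bar\rho\,d\tau+O(h)$, so $\zeta-z=O(h)$. Implicit differentiation shows that $DS_h$ is bounded independently of $h$.

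Apply the homotopy formula to the linear homotopy from the identity to $S_h$. It shows that $S_h^*\bar u-\bar u$ is the sum of an exact form and a term that is $O(h)$. By \eqref{close}, the same is true of $S_h^*G_h^*u-\bar u$. The exterior derivative of this form is bounded, so $|S_h^*G_h^*u-\bar u|\to0$ by Lemma~\ref{criterion}. Since $(u,\mu)\reach(S_h^*G_h^*u,\mu_h)$, Lemma~\ref{formal}(3) completes the proof.
\end{proof}

The vortex lines of $\bar u$ are phantoms from the point of view of $u$. They are not obtained by transporting the vortex lines of $u$, and they may be quite different.

\begin{example}[Vorticity that cancels]
Let $u=x\,dz$ on a flow box containing the origin, and let $\Phi$ be a shear that agrees with $(x,y,z)\mapsto(-x,-y,z)$ near the origin. Averaging $\Phi$ with the identity gives a form $\bar u$ that vanishes near the origin. Yet the approximations in Proposition~\ref{average} have nowhere zero vorticity in the box, and all of their vortex lines cross it.
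\end{example}

\section{Changing the volume form}\label{Volume}

Next we show that the volume form imposes no constraint where the vorticity is nonzero. The idea is to redistribute volume by a shear, compress the resulting error into a thin layer, and average over the position of the layer.

\begin{lemma}\label{levels}
Let $Q$ be a flow box for $u$, and let $\mu,\mu'$ be volume forms. Suppose that $\mu'-\mu$ has compact support in $Q$ and that its density has integral zero on every level of $z$. Then $(u,\mu)\reach(u,\mu')$.
\end{lemma}

\begin{proof}
Moser's method, applied on the levels of $z$, gives a shear $\Phi$ with $\Phi^*\mu=\mu'$. We have $\Phi^*u=u+f\,dz$ for some $f$ with compact support in $Q$. Choose a compact set in $Q$ of the form $\{(x,z)\in J,\ y_0\le y\le y_1\}$ that contains $\supp f$ in its interior. Let $\chi\ge0$ have compact support in $Q$ and be positive on this set, and let $\Psi_t$ be the flow of $\chi\,\partial_y$. For sufficiently large $T$,
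\begin{equation}\label{swept}
f\circ\Psi_T=0\ \text{ on }\{y\ge y_0\},\qquad f\circ\Psi_{-T}=0\ \text{ on }\{y\le y_1\}.
\end{equation}
Let $b$ be a nondecreasing function equal to $-T$ on $(-\infty,-1]$ and to $T$ on $[1,\infty)$. For $\epsilon>0$ and $\xi\in\R$, set
$$S_{\epsilon,\xi}(p)=\Psi_{b((y-\xi)/\epsilon)}(p).$$
Since $b'\ge0$ and $\chi\ge0$, this map has positive derivative along each vortex line of $u$. It is therefore a slide.

Let $\kappa$ be a smooth probability density with support in $(y_0,y_1)$, and let $k(y)=\int_{-\infty}^y\kappa$. For a function $F$ on $Q$, define
$$F_\epsilon(p)=\int F(S_{\epsilon,\xi}(p))\,\kappa(\xi)\,d\xi=\int F(\Psi_{b(\tau/\epsilon)}(p))\,\kappa(y-\tau)\,d\tau.$$
Differentiating the second expression with respect to $p$ produces no factors of $1/\epsilon$. Hence, as $\epsilon\to0$,
$$F_\epsilon\longrightarrow F_0=k\,(F\circ\Psi_T)+(1-k)\,(F\circ\Psi_{-T})\quad\text{in }C^\infty.$$
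By \eqref{swept}, $f_0=0$.

Let $R$ be a function such that $\partial_yR$ is the density of $\mu'$. Then $S_{\epsilon,\xi}^*\mu'$ has density $\partial_y(R\circ S_{\epsilon,\xi})$. Proposition~\ref{average} gives
$$(u,\mu)\reach(u+f\,dz,\mu')\reach(u+f_\epsilon\,dz,\mu_\epsilon),$$
where $\mu_\epsilon$ has density $\partial_yR_\epsilon$. The limiting density is
$$\partial_yR_0=k\,\partial_y(R\circ\Psi_T)+(1-k)\,\partial_y(R\circ\Psi_{-T})+\kappa\,(R\circ\Psi_T-R\circ\Psi_{-T}).$$
This is positive, so it defines a volume form $\mu''$, and $(u,\mu)\reach(u,\mu'')$ by Lemma~\ref{formal}(3). Finally, $R_0=R$ near $\partial Q$. Hence there is a slide $S$ with $R_0\circ S=R$. It satisfies $S^*\mu''=\mu'$ and $S^*u=u$.
\end{proof}

\begin{prop}\label{volume}
Let $W$ be a connected open set on which $du\neq0$. If $\mu$ and $\mu'$ have the same total volume and agree outside a compact subset of $W$, then $(u,\mu)\reach(u,\mu')$.
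\end{prop}

\begin{proof}
Since $W$ is connected, $\mu'-\mu$ is a finite sum of forms, each of which has integral zero and compact support in a flow box. Let $g$ be the density of one of them, and let $\beta(x,y)$ have compact support and integral one. Write $g=g_1+g_2$, where $g_2=\beta\iint g\,dx\,dy$. Then $g_1$ has integral zero on each level of $z$, and $g_2$ has integral zero on each level of $x$. The coordinates $(-z,y,x)$ also make the box a flow box.

Thus $\mu'-\mu=\omega_1+\dots+\omega_m$, where each $\omega_j$ is a difference of the kind allowed in Lemma~\ref{levels}. Add $\omega_1/N,\dots,\omega_m/N$ to $\mu$ in turn, and repeat this $N$ times. For large $N$ all of the intermediate forms are positive, and Lemma~\ref{levels} applies at each step.
\end{proof}

\section{Approximating plugs by plugs}\label{Plugs}

Let $Q$ be a flow box for $u$. Write $Q=D\times I$, where $D$ is the rectangle with coordinates $(x,z)$, and refer to the $y$-direction as vertical.

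\begin{definition}
A {\sl plug} in $Q$ is a 1-form $u'$ on $M$ such that $u'-u$ has compact support in $Q$ and $dy\wedge du'$ is nowhere zero on $Q$. The vortex lines of a plug cross $Q$ from bottom to top, and following them defines its {\sl return map} $g\in\mathcal G$.
\end{definition}

If $H$ has compact support in $Q$, then $u+H\,dy$ is a plug. Its vortex lines satisfy $dx/dy=\partial_zH$ and $dz/dy=-\partial_xH$, so its return map $g$ is generated by the Hamiltonian $H$. Every $g\in\mathcal G$ arises in this way, with $H$ supported over any prescribed subinterval of $I$. By \eqref{affine},
\begin{equation}\label{calabi}
\Hel(u+H\,dy)=\Hel(u)-2\Cal(g).
\end{equation}

\begin{lemma}\label{same}
If plugs $u'$ and $u''$ in $Q$ have the same return map, then $u'\reach u''$ and $\Hel(u')=\Hel(u'')$.
\end{lemma}

\begin{proof}
Let $F$ preserve $y$ and carry each vortex line of $u''$ to the vortex line of $u'$ with the same lower endpoint. Since the return maps agree, $F$ has compact support in $Q$. The closed forms $F^*du'$ and $du''$ have the same kernel and agree near the bottom of $Q$, so they are equal. Hence $F^*u'-u''$ is closed and has compact support in $Q$, and it is therefore exact. It follows that the helicities agree and that $(u',\mu_0)\reach(u'',F^*\mu_0)$. Now apply Proposition~\ref{volume} with $W=Q$.
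\end{proof}

The next lemma is the step at which vortex lines are reconnected.

\begin{lemma}\label{swap}
Let $a,b\in\mathcal G$. If $u_1$ and $u_2$ are plugs in $Q$ with return maps $ba$ and $ab$ respectively, then $u_1\reach u_2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{same}, we may choose the two plugs. Let $A_1=D'\times I_1$ and $A_2=D'\times I_2$, where $D'\subset D$ is a large closed rectangle and $I_1<I_2$ are disjoint closed subintervals of $I$ of equal length. Take $u_1=u+H\,dy$, where $H$ is supported in $A_1\cup A_2$ and generates $a$ in $A_1$ and $b$ in $A_2$.

There is a shear $\Theta$ that exchanges $A_1$ and $A_2$ and is a vertical translation near each. To construct it, exchange their projections to the $(x,y)$-rectangle by a compactly supported isotopy, and damp this isotopy out in the $z$-direction. Take $u_2=u+(H\circ\Theta)\,dy$. Then
$$\Theta^*u_1=u_2+f\,dz,$$
where $f=x\circ\Theta-x$ has compact support in $U=Q\setminus(A_1\cup A_2)$. On $U$ we have $u_2=x\,dz$ and $\Theta^*u_1=(x+f)\,dz$.

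Choose $\chi\ge0$ with compact support $K\subset U$, positive on $\supp f$, and let $\Psi_t$ be the flow of $\chi\,\partial_y$. Along an orbit of this flow, $y$ is bounded and nondecreasing, and it increases at a definite rate on $\supp f$. The time that an orbit spends in $\supp f$ is therefore uniformly bounded. Hence
$$f_T=\frac1T\int_0^Tf\circ\Psi_t\,dt$$
is supported in $K$ and tends to zero uniformly as $T\to\infty$.

For $\xi\in\R^2$, let $\tau_\xi$ be the time one map of $\beta\,(\xi_1\partial_x+\xi_2\partial_y)$, where $\beta$ has compact support in $U$ and equals one near $K$. Choose $r>0$ so that, whenever $\|\xi\|\le r$, we have $\partial_x(x\circ\tau_\xi)>1/2$ and $f_T(\tau_\xi(p))=f_T(p+\xi)$ for all $p$ and $T$. Let $\kappa$ be a smooth probability density supported in the disk of radius $r$.

Apply Proposition~\ref{average} to $\Theta^*u_1$, the shears $\Psi_t\circ\tau_\xi$, and the measure $T^{-1}dt\,\kappa(\xi)\,d\xi$ on $[0,T]\times\R^2$. The average $\bar u$ equals $u_2$ outside a compact subset of $U$, and on $U$ it equals $\bar\psi\,dz$, where
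$$\bar\psi(p)=\int x(\tau_\xi(p))\,\kappa(\xi)\,d\xi+\int f_T(p+\xi)\,\kappa(\xi)\,d\xi.$$
The $x$-derivative of the first term exceeds $1/2$. That of the second is at most $\|f_T\|_{C^0}\|\partial_1\kappa\|_{L^1}$ in absolute value. Fix $T$ so large that $\partial_x\bar\psi>0$. Then $F(x,y,z)=(\bar\psi,y,z)$ extends by the identity to a diffeomorphism with compact support in $U$, and $\bar u=F^*u_2$. We obtain
$$(u_1,\mu_0)\reach(\Theta^*u_1,\Theta^*\mu_0)\reach(F^*u_2,\bar\mu)\reach(u_2,(F^{-1})^*\bar\mu).$$
The last volume form agrees with $\mu_0$ outside a compact subset of $Q$, and $du_2\ne0$ on $Q$. Proposition~\ref{volume} completes the proof.
\end{proof}

\begin{prop}\label{plug}
If two plugs $u'$ and $u''$ in $Q$ have the same helicity, then $u'\reach u''$.
\end{prop}

\begin{proof}
By \eqref{calabi} and Lemma~\ref{same}, the two return maps have the same Calabi invariant. By Proposition~\ref{banyaga}, they differ by a product of commutators. It is therefore enough to pass from a plug with return map $g$ to one with return map $aba^{-1}b^{-1}g$.

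Realize $g$ by a plug with return map $a^{-1}b^{-1}g$ in the lower half of $Q$, followed by a plug with return map $ba$ in the upper half. Now apply Lemma~\ref{swap} in the upper half.
\end{proof}

\section{Homotopies without new zeros}

Let $W\subset M$ be a connected open set.

\begin{definition}
A {\sl nonsingular homotopy} in $W$ is a path of 1-forms $u_t$, $t\in[0,1]$, continuous in the $C^\infty$ topology, such that $du_t$ has no zeros in $W$ and all $u_t-u_0$ are supported in one compact subset of $W$.
\end{definition}

\begin{lemma}\label{path}
If $u_t$ is a nonsingular homotopy in $W$ and $\Hel(u_t)$ is constant, then $u_0\reach u_1$.
\end{lemma}

\begin{proof}
Fix $t_0$ and write $u=u_{t_0}$. Since $[0,1]$ is connected and $\reach$ is transitive, it is enough to show that $u\reach u_t$ and $u_t\reach u$ for all $t$ near $t_0$.

Let $K\subset W$ be a compact set containing the support of every $u_t-u$. Cover $K$ by flow boxes $Q_1,\dots,Q_m\subset W$ for $u$. Since $W$ is connected, we may assume, after adding and repeating boxes, that $Q_j$ meets $Q_{j+1}$. Choose functions $\chi_j$, with compact support in $Q_j$, whose sum is one on $K$. For $0<j<m$, let $\sigma_j=\beta_j\,dy$ in the coordinates of $Q_j$, where $\beta_j\ge0$ is nonzero and has compact support in $Q_j\cap Q_{j+1}$. Then $\int\sigma_j\wedge du\ne0$.

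Set $v_0=u$, $v_m=u_t$, and
$$v_j=u+(\chi_1+\dots+\chi_j)(u_t-u)+r_j\sigma_j\qquad(0<j<m).$$
By \eqref{affine}, for $t$ near $t_0$ there is a unique $r_j$ with $\Hel(v_j)=\Hel(u)$, and $r_j\to0$ as $t\to t_0$. Thus each $v_j$ tends to $u$ in $C^\infty$, and $v_j-v_{j-1}$ is supported in a compact set $K_j\subset Q_j$ that is independent of $t$.

For $t$ near $t_0$, there is a flow box for $v_{j-1}$ that contains $K_j$ and has the same coordinate $y$ as $Q_j$. Indeed, on one level of $y$ we have $dv_{j-1}=\rho\,dx\wedge dz$ with $\rho$ close to one. On that level, replace $x$ by a primitive of $\rho$ that is close to $x$. Then extend $x$ and $z$ to be constant along the vortex lines of $v_{j-1}$. The new coordinates are close to the old ones, so they define a slightly smaller box that still contains $K_j$.

Since $dy\wedge dv_j\neq0$, both $v_{j-1}$ and $v_j$ are plugs in this flow box. By Proposition~\ref{plug}, $v_{j-1}\reach v_j$ and $v_j\reach v_{j-1}$.
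\end{proof}

\begin{lemma}\label{corrugate}
Suppose that $du\neq0$ on $W$ and that $v-u$ has compact support in an open set $V\subset W$. For every $\epsilon>0$ there is a nonsingular homotopy $u_t$ in $W$ with $u_0=u$, with $u_t=u$ outside $V$, and with $|u_1-v|<\epsilon$.
\end{lemma}

\begin{proof}
The form $v-u$ is a finite sum of forms $a\,dz$, each with compact support in a box contained in $V$. Treating these one at a time, we may assume that $v=u+a\,dz$.

In the box, identify a 2-form with the vector field whose contraction with $dx\wedge dy\wedge dz$ it is. Write this vector field as a pair in $\mathbb C\times\R$, the first entry being its $(x,y)$-component. Let $du$ correspond to $(B,B_3)$. Write $a=a_1+a_2$, where $B\ne0$ on $\supp a_1$ and $B_3\neq0$ on $\supp a_2$. Then $d(a_j\,dz)$ corresponds to a pair $(A_j,0)$. Choose $0\le\chi\le1$ with compact support in $\{B\ne0\}$ and equal to one on $\supp a_1$.

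For $t\in[0,1]$ and $\tau\in\R/2\pi\mathbb Z$, define
$$\ell_t(p,\tau)=B\,\exp\Big(\frac{2tA_1}{B}e^{i\tau}\Big)\Big(1+\frac{t\chi}{2}e^{-i\tau}\Big),$$
where $A_1/B$ is extended by zero. This function is nonzero wherever $B$ is nonzero. Expanding the exponential shows that its mean over $\tau$ is $B+t^2A_1$. Hence the solution $\gamma_t$ of
$$i\,\partial_\tau\gamma_t=\ell_t-B-t^2A_1,\qquad\gamma_t(p,0)=0,$$
is periodic in $\tau$. It vanishes when $p\notin\supp\chi$ and when $t=0$. Regard $\gamma_t$ as the 1-form $\operatorname{Re}\gamma_t\,dx+\operatorname{Im}\gamma_t\,dy$, and set
$$u_t=u+t^2a\,dz+h\,\gamma_t(p,z/h).$$
Then $du_t$ corresponds to
$$\big(\ell_t(p,z/h)+t^2A_2,\ B_3\big)+O(h),$$
and the error term is supported in $\supp\chi$. The main term has no zeros: where $B_3=0$ we have $A_2=0$ and $B\ne0$, and so $\ell_t\ne0$. By compactness, $u_t$ is a nonsingular homotopy for small $h$. Finally, $u_1-v$ is $O(h)$ and has bounded exterior derivative, so Lemma~\ref{criterion} applies.
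\end{proof}

\section{Approximating fields by isovortical fields}

We first combine the preceding lemmas into a relative statement, in which nothing is assumed about $u$ outside $W$.

\begin{thm}\label{relative}
Let $W\neq M$ be a connected open set on which $du\ne0$. If $v-u$ has compact support in $W$ and $\Hel(v)=\Hel(u)$, then $u\reach v$.
\end{thm}

\begin{proof}
We may assume that $W$ is nonempty. Then $W$ is not compact, so there is a flow box $Q$ for $u$ whose closure lies in $W\setminus\supp(v-u)$. Let $\sigma=\beta\,dy$, where $\beta\ge0$ is nonzero and has compact support in $Q$. Let $u_t$ be given by Lemma~\ref{corrugate}, with $V=W\setminus\overline Q$, and set
$$r(t)=\frac{\Hel(u)-\Hel(u_t)}{2\int\sigma\wedge du}.$$
On $Q$, the form $u_t+r(t)\sigma$ agrees with the plug $u+r(t)\sigma$. Thus $u_t+r(t)\sigma$ is a nonsingular homotopy in $W$, and by \eqref{affine} it has constant helicity. Lemma~\ref{path} gives $u\reach u_1+r(1)\sigma$.

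As $\epsilon\to0$ in Lemma~\ref{corrugate}, we have $|u_1-v|\to0$. Hence $\Hel(u_1)\to\Hel(u)$ and $r(1)\to0$. Now apply Lemma~\ref{formal}(3).
\end{proof}

\begin{thm}\label{main}
Let $u$ and $v$ be smooth velocity fields on a closed, connected, oriented Riemannian 3-manifold. Suppose that $du$ has finitely many zeros and that $\Hel(u)=\Hel(v)$. Then there is a sequence in $\mathcal O(u)$ that converges to $v$ in $C^\theta$ for every $\theta<1$.
\end{thm}

\begin{proof}
By a diagonal argument, it is enough to show that $u\reach v$ for each fixed $\theta\in(1/2,1)$. If $v$ is closed, then $v$ is a limit of forms $v+\epsilon\beta\,dy$ that are not closed and, by \eqref{affine}, have the same helicity. So we may assume that $dv$ is not identically zero.

Let $Z$ be a nonempty finite set containing the zeros of $du$. Then $W=M\setminus Z$ is connected. Choose $\sigma=\beta\,dy$, with compact support in $W$, so that $\int\sigma\wedge dv\ne0$. After adding an exact form to $v$, we may assume that $w=v-u$ vanishes at each point of $Z$.

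Choose functions $0\le\chi_k\le1$, with $\|d\chi_k\|_{C^0}=O(k)$, that equal zero within distance $1/k$ of $Z$ and equal one beyond distance $2/k$. Then $(1-\chi_k)w$ is $O(1/k)$ and has bounded exterior derivative. By Lemma~\ref{criterion}, the forms $v_k=u+\chi_kw$ satisfy $|v_k-v|\to0$, and hence $\Hel(v_k)\to\Hel(u)$. For large $k$ we have $v_k=v$ near $\supp\sigma$. By \eqref{affine}, there are numbers $r_k\to0$ with $\Hel(v_k+r_k\sigma)=\Hel(u)$.

Theorem~\ref{relative} gives $u\reach v_k+r_k\sigma$, and Lemma~\ref{formal}(3) gives $u\reach v$.
\end{proof}

By Thom's transversality theorem, $du$ is transverse to the zero section for a $C^\infty$ open and dense set of velocity fields $u$. Theorem~\ref{main} applies to all of these.

\begin{cor}\label{sobolev}
Suppose that $du$ has finitely many zeros. The $H^s$ closure of $\mathcal O(u)$ in the space of smooth velocity fields is
\begin{enumerate}
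\item the set of fields with helicity $\Hel(u)$, if $1/2\le s<1$, and
\item the whole space, if $0\le s<1/2$.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement follows from Theorem~\ref{main}, since $C^\theta\subset H^s$ for $\theta>s$ and helicity is continuous in $H^{1/2}$.

For the second, it is enough to approximate an arbitrary $v$ in $H^s$ by fields of helicity $\Hel(u)$. Let $\beta$ have compact support in a box, with $\int\beta^2\,dx\,dy\,dz=1$, and set
$$w=cN^{-1/2}\beta\,(\cos Nz\,dx\pm\sin Nz\,dy).$$
Then $\Hel(w)=\mp c^2$, so $\Hel(v+w)=\Hel(v)\mp c^2+O(cN^{-1/2})$. By the intermediate value theorem, for large $N$ we can choose the sign and a bounded $c$ so that $\Hel(v+w)=\Hel(u)$. For $s<\alpha<1/2$, the $C^\alpha$ norm of $w$ is $O(N^{\alpha-1/2})$. Hence $Pw\to0$ in $H^s$.
\end{proof}

\begin{cor}\label{casimir}
Let $\mathcal I$ be a function on the smooth velocity fields that is constant on orbits. If $\mathcal I$ is continuous in $C^\theta$ for some $\theta<1$, or in $H^s$ for some $s<1$, then $\mathcal I$ is a function of helicity. If it is continuous in $H^s$ for some $s<1/2$, then it is constant.
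\end{cor}

\begin{proof}
Start with a field whose vorticity has finitely many zeros, and insert a plug in one of its flow boxes. This creates no zeros, and by \eqref{calabi} it can produce any value of helicity. Thus every level set of helicity contains a field to which Theorem~\ref{main} and Corollary~\ref{sobolev} apply.
\end{proof}

Finally, we show that Corollary~\ref{sobolev} does not extend to $s=1$. The obstruction is the energy bound of Arnold \cite{Arnold2}, applied to a union of vortex lines. Compare \cite{FH}.

\begin{example}[Dense in $H^s$ for all $s<1$, but not in $H^1$]\label{sharp}
On the flat torus $(\R/2\pi\mathbb Z)^3$, let
$$u=\sin z\,dx+\sin2z\,dy.$$
This is a velocity field. Its vorticity has no zeros, because $\cos z$ and $\cos2z$ have no common zero. We compute $u\wedge du=2\sin^3z\,dx\wedge dy\wedge dz$, so $\Hel(u)=0$. By Theorem~\ref{main}, the zero field lies in the $H^s$ closure of $\mathcal O(u)$ for every $s<1$.

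Let $u_+$ equal $u$ for $0\le z\le\pi$ and equal zero elsewhere. This form is Lipschitz, its helicity is positive, and $du_+$ is the restriction of $du$ to the same region. Since helicity is unchanged by adding closed forms, Hodge theory gives $|\Hel(w)|\le C\|dw\|_{L^2}^2$ for every Lipschitz 1-form $w$. Hence, for every $G$ isotopic to the identity,
$$0<\Hel(u_+)=\Hel(G^*u_+)\le C\|dG^*u_+\|^2_{L^2}\le C\|dG^*u\|^2_{L^2}.$$
The zero field therefore does not lie in the $H^1$ closure of $\mathcal O(u)$.
\end{example}

\end{document}
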